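# Growth of Sobolev norms for the nonlinear Schrödinger equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the NLS on the circle with any analytic gauge-invariant nonlinearity of order at least five. For every $s>0$, $s\neq1$, we construct solutions that start arbitrarily small in $H^s$ and become arbitrarily large. The same follows on every flat torus. For the defocusing quintic equation and small $s>0$, we prove that Baire-generic data in $H^s(\mathbb T)$ give global solutions with unbounded $H^s$ norm.

## 1. Introduction

We study
$$iu_t+u_{xx}=f(|u|^2)u,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1.1}$$
where $f$ is real analytic near $0$ and
$$f(I)=\gamma I^{d-1}+O(I^d),\qquad \gamma\ne0,\quad d\ge3 .$$

### Previous results

Bourgain [2] asked whether solutions of a defocusing NLS on a torus can have unbounded Sobolev norms. The known results for small data need at least two space dimensions.

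- Colliander, Keel, Staffilani, Takaoka and Tao [5] found solutions of the cubic NLS on $\mathbb T^2$ that grow from arbitrarily small to arbitrarily large in $H^s$, $s>1$. Guardia and Kaloshin [14] estimated the time. Haus and Procesi [17] treated the quintic equation, and Guardia, Haus and Procesi [13] treated all analytic nonlinearities on $\mathbb T^2$. Giuliani and Guardia [10] obtained results for the cubic equation on irrational two-tori.
- Hani [15] observed that such growth near *every* datum would make generic orbits unbounded. For $0<s<1$ it is known near plane waves [15] and near certain finite-gap tori [12] on $\mathbb T^2$. Generic unboundedness is known for the integrable Szegő equation [9].
- Unbounded orbits of the cubic NLS were constructed on $\mathbb R\times\mathbb T^2$ in [16]. A recent preprint of Chen [4] constructs them on the square torus $\mathbb T^2$ for each $s>1$.

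These NLS constructions use rectangles of frequencies, which do not exist in $\mathbb Z$. On the circle, the known small solutions exchange energy among a few modes and grow by a bounded factor [11, 18]. Kuksin's growth results [20] require large data. In [13], the authors give "negative evidence about the possibility of extending these results to the NLS on the circle".

### Results

**Theorem 1.** *Let $s>0$, $s\ne1$. For all $\delta,K>0$ there are $T>0$ and a smooth solution of (1.1) on $[0,T]$ with*
$$\|u(0)\|_{H^s}\le\delta,\qquad \|u(T)\|_{H^s}\ge K,\qquad \sup|u|\le\delta .$$

Conservation of mass and energy excludes $s=0$ and $s=1$. Among pure powers, only the integrable cubic equation is left out.

**Corollary.** *Theorem 1 holds for $iu_t+\Delta u=f(|u|^2)u$ on every flat torus, rational or not, of every dimension.*

Indeed, take $u(t,x)=V(|k|^2t,k\cdot x)$, with $k\neq0$ in the dual lattice, and apply Theorem 1 to $f/|k|^2$.

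**Theorem 2.** *Consider $iu_t+u_{xx}=|u|^4u$ on $\mathbb T$, and let $0<s\le s_0:=1/4000$.*

*(a) For every $K$, every nonempty open subset of $H^s(\mathbb T)$ contains a smooth datum whose solution satisfies $\|u(T)\|_{H^s}>K$ at some $T>0$.*

*(b) For a dense $G_\delta$ set of data in $H^s(\mathbb T)$, the solution exists for all $t\ge0$ and*
$$\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty .$$

To my knowledge, this is the first proof of unbounded orbits for a defocusing NLS on the circle, and of generic unboundedness for a defocusing NLS on any torus.

The value of $s_0$ is not optimized. The data in (b) necessarily have infinite energy. I do not obtain a single unbounded orbit on the circle for $s>1$, and I do not estimate $T$ in Theorem 1.

### Method

The obstruction noted in [13] is that the self-interaction of each mode dominates any sparse family of six-wave resonances. We instead excite a whole progression of $N$ modes. Each mode then takes part in about $N^2\log N$ resonances. The logarithm lets these beat both the self-interaction and the higher-order terms. The limit $N\to\infty$ is the continuous resonant equation of [7, 3, 8].

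The main new step is a growth mechanism for that equation. Place a small wave packet at distance $r\gg1$ from a Gaussian. The packet moves under the effective Hamiltonian $c\,(x^2+\xi^2)^{-1/2}$, so it circles the Gaussian in phase space. Its position, which costs nothing in $H^s$, turns into frequency.

**Notation.** We write $\sum\pm$ for an alternating sum starting with $+$. In a product $\prod F_i^\pm$, the factors with even index are conjugated.

## 2. Growth for the continuous resonant equation

In this section functions live on $\mathbb R$, $\|\cdot\|$ is the $L^2$ norm, $D=-i\partial_x$, and $U(t)=e^{-itD^2/2}$. The equation and its Hamiltonian are
$$i\partial_\tau g=\mathcal T(g):=\int_{\mathbb R}U(-t)\big(|U(t)g|^4U(t)g\big)\,dt,\qquad H(g)=\iint|U(t)g|^6dx\,dt.\tag{2.1}$$

**Theorem 3.** *Let $s>0$, $s\neq1$ and $K>0$. There are a Schwartz solution $g\ne0$ of (2.1) and $\tau_*>0$ with $\||D|^sg(\tau_*)\|\ge K\||D|^sg(0)\|$.*

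### 2.1 Symmetries and Gaussians

We first recall standard facts; see [8]. By the Strichartz inequality $H(g)\lesssim\|g\|^6$, equation (2.1) is a polynomial ODE in $L^2$. It conserves $\|g\|$ and $H$, so its solutions are global.

Let $\mathcal A=(x^2+D^2-1)/2$, and let $h_n$ be the normalized Hermite functions, so that $\mathcal Ah_n=nh_n$. The lens transform $t=\tan\theta$ gives
$$H(g)=\int_{-\pi/2}^{\pi/2}\!\int|e^{-i\theta\mathcal A}g|^6dx\,d\theta ,\tag{2.2}$$
and the inner integral is $\pi$-periodic in $\theta$.

Hence $H$ is invariant under the group $\Gamma$ generated by phases, translations, modulations, unitary dilations and the operators $e^{-i\theta\mathcal A}$. This group quantizes the affine symplectic maps of the plane and contains the Fourier transform. The flow commutes with $\Gamma$ and conserves $\|xg\|$ and $\|Dg\|$. The operators $x$ and $D$ obey a Leibniz rule on $\mathcal T$. By induction and Gronwall's inequality, Schwartz data therefore give solutions in $C^1(\mathbb R;\mathcal S)$.

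The set of Gaussians is
$$\mathcal G=\{e^{-ax^2+bx+c}:\operatorname{Re}a>0\}=\{\lambda\Pi h_0:\lambda>0,\ \Pi\in\Gamma\}.$$
A bounded sequence in $\mathcal G$ either has a subsequence whose parameters converge or tends weakly to zero.

Since $\mathcal T$ commutes with $e^{-i\theta\mathcal A}$, we have $\mathcal T(h_0)=\omega_0h_0$ with $\omega_0=H(h_0)$. Thus $\mathcal T(G)=\omega_0\|G\|^4G$ for every $G\in\mathcal G$.

**Lemma 4.** *If $\|g(0)-h_0\|\le\varepsilon$ and $\varepsilon$ is small, then $\operatorname{dist}(g(\tau),\mathcal G)\lesssim\varepsilon$ for all $\tau$.*

*Proof.* We use the nondegeneracy of the Gaussian, due to [6], and include the computation. The quantity $\mathcal E(g)=\omega_0\|g\|^6-H(g)$ is conserved. For $w=\sum_{n\ge1}w_nh_n$, formula (2.2) gives
$$\mathcal E(h_0+w)=3\omega_0\sum(1-3c_n)|w_n|^2+O(\|w\|^3),\qquad c_n=\frac{\int h_0^4h_n^2}{\int h_0^6}.$$
Mehler's formula gives $\sum c_nz^n=((1-z)(1+z/3))^{-1/2}$. Equivalently,
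$$c_n=\frac1\pi\int_0^\pi\Big(\frac{1+2\cos\theta}3\Big)^nd\theta .$$
It follows that $\sup_{n\ge3}|c_n|<c_2=1/3$.

Suppose that $\|g\|\asymp1$ and that $g$ is close to $\mathcal G$. By the alternative above, $g$ has a nearest point in $\mathcal G$. After applying a symmetry and a scalar, we may take this point to be $h_0$. Then $g-h_0$ is orthogonal to the tangent space $\operatorname{span}_{\mathbb C}(h_0,h_1,h_2)$. Hence $\mathcal E(g)\asymp\operatorname{dist}(g,\mathcal G)^2$. Conservation of $\mathcal E$ and continuity in $\tau$ finish the proof. ∎

### 2.2 Transport far from a Gaussian

Consider a sequence $r\to\infty$, numbers $\varepsilon=\varepsilon_r$ and Schwartz solutions $g=g_r$ satisfying the following assumption.

> **(A)** We have $r^{-2}\le\varepsilon\le r^{-1}\log r$ and $\|g(0)-h_0\|\le\varepsilon$. All the functions $g_r(\tau)$, $0\le\tau\le r^3$, lie in one compact subset of $L^2$.

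Start at $\tau_0=0$. At time $\tau_j$, choose a Gaussian $G_j$ within $O(\varepsilon)$ of $g(\tau_j)$. Put $\omega=\omega_0\|G_j\|^4$ and $\tau_{j+1}=\tau_j+2\pi/\omega$. On $[\tau_j,\tau_{j+1})$ write
$$g=G+w,\qquad G(\tau)=e^{-i\omega(\tau-\tau_j)}G_j .\tag{2.3}$$
On each interval $G$ solves (2.1), so $\|w\|\lesssim\varepsilon$ throughout. By (A), the parameters of $G$ stay in a compact set.

Let $\operatorname{Op}(a)$ be the Weyl quantization of $a(x/r,\xi/r)$. We use two standard facts [22, Ch. 4]. First, $\|\operatorname{Op}(a)\|$ is bounded by a fixed $C_b^\infty$ seminorm of $a$. Second, for $a,b$ in bounded subsets of $C_b^\infty$,
$$i[\operatorname{Op}(a),\operatorname{Op}(b)]=r^{-2}\operatorname{Op}(\{a,b\})+O(r^{-4}),\qquad\{a,b\}=a_\xi b_x-a_xb_\xi .\tag{2.4}$$

Define $\Lambda_G=3\int U(-t)|U(t)G|^4U(t)\,dt$. By polarizing (2.2), the unscaled Weyl symbol of $\Lambda_{h_0}$ at $\zeta=(x,\xi)$ is
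$$\lambda_{h_0}(\zeta)=3\int_{-\pi/2}^{\pi/2}h_0^4(|\zeta|\sin\theta)\,d\theta .$$
All its derivatives are bounded.

For Schwartz $F$, we have $R\int_{-\pi/2}^{\pi/2} F(R\sin\theta)\,d\theta\to\int F$ as $R\to\infty$. Apply this to $F=(y\partial_y)^jh_0^4$ for each $j$, and use covariance under $\Gamma$. For the Gaussians in (2.3) we obtain, uniformly,
$$r\lambda_G(r\zeta)-p_G(\zeta)\to0\quad\text{in }C_b^\infty(|\zeta|\ge c),\ \text{for every }c>0 .\tag{2.5}$$
Here $p_G=q_G^{-1/2}$, and $q_G$ ranges over a compact set of positive definite quadratic forms.

**Proposition 5.** *Assume (A). Let $b=\psi\circ\ell$, where $\psi\in C_c^\infty(0,\infty)$ is real and $\ell\ne0$ is a linear form on $\mathbb R^2$. Uniformly for $0\le\tau\le r^3$,*
$$\langle\operatorname{Op}(b)w,w\rangle\Big|_0^\tau=r^{-3}\int_0^\tau\langle\operatorname{Op}(\{p_G,b\})w,w\rangle\,d\tau'+o(\varepsilon^2).\tag{2.6}$$

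*Proof.* After applying some $e^{-i\theta\mathcal A}$ and rescaling $\psi$, we may assume $\ell=\xi$. Since $\operatorname{Op}(b)G=O(r^{-\infty})$, we may replace $w$ by $g$ on the left.

Put $\varphi(\xi)=r\psi(\xi/r)$. It is supported where $\xi\asymp r$, and $|\varphi^{(j)}|\lesssim r^{1-j}$.

There is a positive measure $\nu$ on the cone $\{\sum\pm\xi_i=\sum\pm\xi_i^2=0\}\subset\mathbb R^6$ such that
$$\iint\prod_{i=1}^6(U(t)f_i)^\pm dx\,dt=\int\prod\hat f_i(\xi_i)^\pm d\nu .$$
Symmetrizing, as in the I-method, gives
$$\frac d{d\tau}\langle\varphi(D)g,g\rangle=\frac i3\int\Phi\prod\hat g(\xi_i)^\pm d\nu,\qquad\Phi=\sum\pm\varphi(\xi_i).\tag{2.7}$$
A term is negligible if its integral over $[0,\tau]$ is $o(\varepsilon^2r)$. In particular, terms of size $o(\varepsilon^2r^{-2})$ are negligible.

In the rest of the proof, $\lessapprox$ hides powers of $\log r$, so that $\varepsilon\lessapprox r^{-1}$. Insert $g=G+w$ in (2.7). Up to $O(r^{-\infty})$, we may restrict each Gaussian factor to *low* frequencies $|\xi|\le\log r$, where $\varphi=0$.

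*Step 1: three estimates.* Let $\|f_i\|=1$.

1. We have $\int\prod|\hat f_i|\,d\nu\lesssim1$.
2. If one factor is low and another is supported in $|\xi|\ge R\ge2\log r$, then this integral is $\lessapprox R^{-1/4}$.
3. If two factors are low and $a,b,c,e$ are the other four indices, then
$$\int|\xi_a-\xi_b|^{1/2}|\xi_c-\xi_e|^{1/2}\prod|\hat f_i|\,d\nu\lessapprox1 .$$

Estimate 1 is the Strichartz inequality.

For the other two, note that $(\xi,\xi')\mapsto(\xi\pm\xi',\xi^2\pm\xi'^2)$ has Jacobian $2|\xi-\xi'|$ and is at most two-to-one off the diagonal. By Plancherel, a product of two free waves with the multiplier $|\xi-\xi'|^{1/2}$ is bounded in $L^2_{t,x}$. This is the bilinear estimate of [21]. Low waves are $\lessapprox1$ in $L^\infty_{t,x}$, which proves estimate 3.

In estimate 2, the product of the two special waves is $\lesssim R^{-1/2}$ in $L^2$ and $\lessapprox1$ in $L^6$. It is therefore $\lessapprox R^{-1/4}$ in $L^3$. Put the other four waves in $L^6$.

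*Step 2: the nonlinear terms.* Let $q$ be the number of factors $w$. Where $\Phi\ne0$, one of them has frequency $\asymp r$. If all the factors $w$ have the same sign, this contradicts $\sum\pm\xi_i^2=0$. The case $q=2$ with opposite signs is treated in Step 3. Up to relabelling and an overall sign, the other cases are as follows.

**Case $q=5$ or $6$.** Use $|\Phi|\lesssim r$. Estimates 2 and 1 give $\lessapprox\varepsilon^5r^{3/4}$ and $\lesssim\varepsilon^6r$ respectively. Both are negligible.

**Case $q=3$, signs $(+,+,-)$.** Suppose the other three frequencies are at most $m$ in size, with $m\le r^{1/4}$. Put $\mu=\xi_1+\xi_2-\xi_3=O(m)$. Then
$$2(\xi_1-\mu)(\xi_2-\mu)=\mu^2-(\xi_1^2+\xi_2^2-\xi_3^2)=O(m^2).$$
One factor on the left, say the first, has size $\gtrsim r$. Hence $|\xi_3-\xi_1|=|\xi_2-\mu|\lesssim m^2/r$, and $\varphi(\xi_2)=0$. This gives
$$|\Phi|\lesssim m^2/r.\tag{2.8}$$
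With $m=\log r$, estimate 2 bounds the term by $\lessapprox\varepsilon^3r^{-5/4}$, which is negligible.

**Case $q=4$, signs $(+,-,+,-)$.** We may assume $\xi_1\asymp r$. Put $\mu=\xi_1-\xi_2+\xi_3-\xi_4$, so that $|\mu|\lessapprox1$. The identity
$$\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2=2(\xi_2-\xi_3)(\xi_4-\xi_3)+2\mu\xi_1-\mu^2$$
gives $|(\xi_2-\xi_3)(\xi_4-\xi_3)|\lessapprox r$. Moreover,
$$\Phi=\varphi(\xi_2+\xi_4-\xi_3)-\varphi(\xi_2)-\varphi(\xi_4)+\varphi(\xi_3)+O(|\mu|).$$
Since $|\varphi''|\lesssim1/r$, we get $|\Phi|\lessapprox1$. Estimate 2 bounds the term by $\lessapprox\varepsilon^4r^{-1/4}$, which is negligible.

**Case $q=4$, signs $(+,+,+,-)$.** Where one of the four frequencies is at most $r^{1/4}$ in size, either $\Phi=0$ or (2.8) applies. That region contributes $O(\varepsilon^4r^{-1/2})$. We may therefore replace $w$ by $w^\sharp=1_{|D|>r^{1/4}}w$.

Let $\eta_1,\eta_2$ be the Gaussian frequencies. On the cone,
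$$|\Phi|\lesssim\max|\xi_i|\lesssim|\eta_1|+|\eta_2|+\sum_{\{a,b,c\}=\{1,2,3\}}|\xi_a-\xi_b|^{1/2}|\xi_c-\xi_4|^{1/2}.$$
By homogeneity, it suffices to check that the right side vanishes only at the origin. If it vanishes, then $\xi_4=\xi_1+\xi_2+\xi_3$ and $\xi_1^2=\xi_2^2=\xi_3^2$. So $\xi_4^2$ equals $\xi_1^2$ or $9\xi_1^2$. It also equals $3\xi_1^2$, so all the frequencies vanish.

By estimates 1 and 3, the term is thus a four-linear form in $w^\sharp$ of norm $\lessapprox1$. The two Gaussian factors have the same sign. On $[\tau_j,\tau_{j+1})$ the form is therefore $e^{\pm2i\omega\tau}$ times a fixed form.

Estimate 2 and duality, applied to $i\partial_\tau w=\mathcal T(G+w)-\mathcal T(G)$, give
$$\|\partial_\tau w^\sharp\|\lessapprox\varepsilon r^{-1/16}+\varepsilon^5 .$$
Hence the integral of the term over a complete interval is $\lessapprox\varepsilon^4r^{-1/16}$. There are $O(r^3)$ such intervals, and a last incomplete one contributes $\lessapprox\varepsilon^4$. The total is negligible.

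*Step 3: the main term.* The nine terms with one $w$ and one $\bar w$ add up to $\langle i[\Lambda_G,\varphi(D)]w,w\rangle+O(r^{-\infty})$.

Choose $c>0$ with $\operatorname{supp}\psi\subset[4c,\infty)$. Split $\lambda_G$ using a smooth cutoff at scale $r$, supported in $|\zeta|\le cr$ and equal to one near $0$.

In Fourier variables, the inner part has a kernel supported in $|\xi+\xi'|\le2cr$ and bounded by $C_Mr\langle\xi-\xi'\rangle^{-M}$ for every $M$. Its products with $\varphi(D)$ are therefore $O(r^{-\infty})$. Applying (2.4) and (2.5) to the outer part gives
$$i[\Lambda_G,\varphi(D)]=r^{-2}\operatorname{Op}(\{p_G,b\})+o(r^{-2}).$$
Integrate (2.7) and divide by $r$. ∎

### 2.3 Proof of Theorem 3

Take
$$g(0)=h_0+\varepsilon h_0(\cdot-r).$$

**Lemma 6.** *For these data, (A) is incompatible with $\sup_{0\le\tau\le r^3}\|Dw\|=o(\varepsilon r)$.*

*Proof.* Suppose both hold. For $a$ in a bounded subset of $C_b^\infty$, write $a(x,\xi)=a(x,0)+\xi\tilde a(x,\xi)$. Since $\operatorname{Op}(\xi\tilde a)=\operatorname{Op}(\tilde a)D/r+O(r^{-2})$, we have
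$$\operatorname{Op}(a)w=a(x/r,0)\,w+o(\varepsilon).\tag{2.9}$$

For real $\chi\in C_c^\infty(0,\infty)$, put $F_\chi(\tau)=\varepsilon^{-2}\langle\chi(x/r)w,w\rangle$. Proposition 5 with $\ell=x$ gives
$$|F_\chi(\tau)-\chi(1)|\le C_\chi\tau/r^3+o(1).\tag{2.10}$$

Choose $\psi$ with $\psi'(1)=1$. Subtract (2.6) for $\ell=x$ from (2.6) for $\ell=x+\xi$. By (2.9), the left sides cancel up to $o(\varepsilon^2)$. On the line $\xi=0$, the difference of the two Poisson brackets is
$$-\partial_xp_G(x,0)\,\psi'(x)=p_G(1,0)\chi(x),\qquad\chi(x):=x^{-2}\psi'(x).$$
Using (2.9) again, we obtain
$$r^{-3}\int_0^\tau p_G(1,0)F_\chi\,d\tau'=o(1).$$
But $p_G(1,0)\gtrsim1$. By (2.10), $F_\chi\ge1/2$ on $[0,cr^3]$ for a small fixed $c>0$. This is a contradiction. ∎

Now suppose Theorem 3 fails for some $s$ and $K$.

*Case $s>1$.* Take $\varepsilon=r^{-\kappa}$ with $1<\kappa<\min(s,2)$. The conserved norms $\|xg\|$ and $\|Dg\|$ are bounded, so (A) holds. Since $\||D|^sg(0)\|\lesssim1$, our supposition gives $\||D|^sw\|\lesssim1$ on $[0,r^3]$. By interpolation,
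$$\|Dw\|\lesssim\varepsilon^{1-1/s}=\varepsilon r^{\kappa/s}=o(\varepsilon r).$$
This contradicts Lemma 6.

*Case $0<s<1$.* Take $\varepsilon=r^{-1}\log r$. The Fourier transform of $g$ is also a solution, so our supposition gives
$$\||x|^sg(\tau)\|\le K\||x|^sg(0)\|\lesssim1+\varepsilon r^s\lesssim1 .$$
Also $\|Dg(\tau)\|=\|Dg(0)\|\lesssim1$. Hence (A) holds, and $\|Dw\|\lesssim1=o(\varepsilon r)$. This again contradicts Lemma 6. ∎

## 3. From the line to the lattice

The limit in this section goes back to [7, 3]. We prove the version that we need.

For a sequence $a=(a_n)_{n\in\mathbb Z}$ put
$$R_j(a)_n=\sum_{\substack{\sum\pm n_i=n\\ \sum\pm n_i^2=n^2}}\ \prod_{i=1}^{2j-1}a_{n_i}^\pm,\qquad H_j(a)=\sum_nR_j(a)_n\bar a_n\in\mathbb R,\qquad H_0=1 .$$
Then $R_1(a)=a$ and $R_2(a)=2H_1a-|a|^2a$, where $(|a|^2a)_n=|a_n|^2a_n$.

Fix $\sigma\ge2$. For large $N$ put
$$\|a\|_N=\sup_n\langle n/N\rangle^\sigma|a_n|,\qquad Z_N=\tfrac{12}\pi N^2\log N .$$
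A *box* means a cube of side $O(N)$, located anywhere.

**Lemma 7.** *Uniformly in $y_0,z_0\in\mathbb R^2$ and $c\in\mathbb R$, a box contains $O(N^2\log N)$ points $(y,z)\in\mathbb Z^2\times\mathbb Z^2$ with $(y-y_0)\cdot(z-z_0)=c$.*

*Proof.* The value $y=y_0$ contributes $O(N^2)$ points. So do all the $y$ for which there is at most one $z$.

For any other $y$, subtracting two solutions shows that $y-y_0$ is orthogonal to a primitive vector $e\in\mathbb Z^2$ with $|e|\lesssim N$. Given $e$, there are $O(N/|e|)$ such $y$, each with $O(N/|e|)$ solutions $z$. Finally, $\sum_{|e|\lesssim N}(N/|e|)^2\lesssim N^2\log N$. ∎

The solutions of $n_1-n_2+n_3-n_4+n_5=n$ are parametrized bijectively by $(y,z)\in\mathbb Z^4$ through $n_i=n+m_i(y,z)$, where
$$(m_1,\dots,m_5)=(z_1-y_2,\ z_1-y_1-y_2,\ z_2,\ z_2-y_2,\ -y_1-y_2).\tag{3.1}$$
In these variables, $\sum\pm n_i^2=n^2+2y\cdot z$.

**Lemma 8.** *(i) For $j\ge3$, the multilinear operator associated with $R_j$ has norm $O(N^{2j-4}\log N)$ for $\|\cdot\|_N$.*

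*(ii) Uniformly for $g$ in bounded subsets of $\mathcal S$,*
$$\big\|Z_N^{-1}R_3\big(\hat g(\cdot/N)\big)-\widehat{\mathcal T(g)}(\cdot/N)\big\|_N\lesssim1/\log N,$$
*where the Fourier transform is the unitary one.*

*Proof.* (i) Fix $n$ and $n_6,\dots,n_{2j-1}$, and apply (3.1) and Lemma 7 to the first five variables. This shows that a box contains $O(N^{2j-4}\log N)$ resonant tuples with output $n$.

In each tuple some input satisfies $|n_i|\gtrsim|n|$, and its weight absorbs $\langle n/N\rangle^\sigma$. Split each of the other inputs into intervals of length $N$. Then $n_i$ also lies in an interval of length $O(N)$. The remaining weights are summable over the intervals.

(ii) Put $\xi=n/N$ and $\Psi(y,z)=\prod\hat g(\xi+m_i(y,z))^\pm$. The five arguments determine $(\xi,y,z)$ linearly, so $\langle\xi\rangle^\sigma\Psi$ is bounded in $\mathcal S(\mathbb R^4)$. All the errors below therefore carry a factor $\langle\xi\rangle^{-\sigma}$.

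For a unit vector $\vartheta$, let $I(\vartheta)=\iint\Psi(p\vartheta,q\vartheta^\perp)\,dp\,dq$. Then
$$\widehat{\mathcal T(g)}(\xi)=\frac1{2\pi}\int\delta(y\cdot z)\Psi\,dy\,dz=\frac1{4\pi}\int_{S^1}I .$$

The lattice sum is $\sum_{y\cdot z=0}\Psi(y/N,z/N)$. The terms with $y=0$ or $z=0$ contribute $O(N^2)$. Every other pair can be written in exactly two ways as $(pe,qe^\perp)$, with $e$ primitive and $p,q$ nonzero integers.

If $|e|>N$, the sum over $p,q$ is $O((N/|e|)^4)$. If $|e|\le N$, it is a Riemann sum equal to $(N/|e|)^2I(e/|e|)+O(N/|e|)$. The lattice sum is therefore
$$\frac{N^2}2\sum_{e\text{ primitive},\ |e|\le N}|e|^{-2}I(e/|e|)+O(N^2).$$
By Möbius inversion, the sum over $e$ equals
$$\sum_{k\le N}\frac{\mu(k)}{k^2}\Big(\log\frac Nk\int_{S^1}I+O(1)\Big)=\frac6{\pi^2}\log N\int_{S^1}I+O(1).\qquad∎$$

**Proposition 9.** *Fix a Schwartz solution $g$ of (2.1) on $[0,\tau_*]$. Consider*
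$$i\partial_ta=R_3(a)+\sum_{j=4}^d\kappa_jR_j(a)+\kappa(t)|a|^2a+\theta(t)a,\qquad a_n(0)=\beta\,\hat g(0,n/N).\tag{3.2}$$
*Here the coefficients are real, the $\kappa_j$ are fixed, $\kappa$ and $\theta$ are continuous, and $|\kappa|\lesssim1$. Suppose that $\beta^2N^2\log N\to\infty$. If $d>3$, suppose also that $\beta N\to0$.*

*Put $T=\tau_*/(\beta^4Z_N)$. Then for $0\le t\le T$, as long as the coefficients are defined,*
$$\big\|\beta^{-1}e^{i\int_0^t\theta}a(t)-\hat g(\beta^4Z_Nt,\cdot/N)\big\|_N=o(1)\qquad(N\to\infty),$$
*uniformly in $t$.*

*Proof.* Let $A=\beta^{-1}e^{i\int\theta}a$ and $\tau=\beta^4Z_Nt$. While $\|A\|_N$ stays bounded, Lemma 8(i) gives
$$i\partial_\tau A=Z_N^{-1}R_3(A)+O\Big(\frac1{\beta^2Z_N}+\sum_{j=4}^d(\beta N)^{2j-6}\Big).$$
The error is $o(1)$. The map $Z_N^{-1}R_3$ is Lipschitz on bounded sets, uniformly in $N$. Lemma 8(ii) and Gronwall's inequality give the claim, including existence up to time $T$. ∎

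## 4. Proof of Theorem 1

The *profile* of $u=\sum u_k(t)e^{i(kx-k^2t)}$ is the sequence $(u_k)$. In the equation for the profile, a monomial with inputs $k_i$ and output $k_{\rm out}=\sum\pm k_i$ carries the factor $e^{i\Omega t}$, where
$$\Omega=k_{\rm out}^2-\sum\pm k_i^2\in\mathbb Z .$$

We add a constant mode, which produces a quintic interaction when $d>3$. So we use the frequency $0$ with amplitude $b$, and the frequencies $1+Ln$ with amplitudes $a_n$.

For a monomial in these modes, let $j$ be the number of factors $a$ minus the number of factors $\bar a$. Let $P$ and $E$ be the corresponding signed sums of the $n_i$ and of the $n_i^2$. The output is $j+LP$, and
$$\Omega=j(j-1)+2(j-1)PL+(P^2-E)L^2.\tag{4.1}$$
For fixed indices and large $L$, this vanishes in exactly two cases:

- $j=1$ and $E=P^2$;
- $j=P=E=0$.

When $|b|=1$, these monomials of $\gamma|u|^{2d-2}u$ give the system
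$$i\partial_\tau a=\gamma\sum_{l=1}^d\binom dl\binom{d-1}{l-1}R_l(a),\qquad i\partial_\tau b=\gamma b\sum_{l=0}^{d-1}\binom dl\binom{d-1}lH_l(a).\tag{4.2}$$
The second equation preserves $|b|=1$. The first has the form (3.2) after a linear change of time, and after conjugation if $\gamma<0$.

Apply Theorem 3 and Proposition 9 with $\sigma=s+2$ and $\beta=N^{-1}(\log N)^{-1/4}$. The sums $\beta^{-2}N^{-2s-1}\sum|n|^{2s}|a_n|^2$ converge to $\||D|^sg\|^2$ at corresponding times. Fixing a large $N$, we get a solution of (4.2) on an interval $[0,\tau_1]$, of class $C^1$ in $\ell^1$ and with rapidly decreasing data, such that
$$S(\tau_1)\ge\frac{4K}\delta S(0)>0,\qquad S(\tau)^2:=\sum|n|^{2s}|a_n(\tau)|^2 .$$

Now let $L\to\infty$, and put $\eta=\delta/(2L^sS(0))$. Let $u$ solve (1.1) with
$$u(0)=\eta\Big(1+\sum_na_n(0)e^{i(1+Ln)x}\Big).$$
Write its profile as $\eta B(\tau)$, with $\tau=\eta^{2d-2}t$. Since $\ell^1$ is a convolution algebra, on bounded subsets of $\ell^1$ we have
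$$i\partial_\tau B_k=\gamma\sum_{\sum\pm k_i=k}e^{i\Omega\tau/\eta^{2d-2}}\prod_{i=1}^{2d-1}B_{k_i}^\pm+O_{\ell^1}(\eta^2).\tag{4.3}$$
The sum is Lipschitz on these sets, uniformly in $L$.

Define $B^{\rm app}$ by $B_0^{\rm app}=b$ and $B^{\rm app}_{1+Ln}=a_n$, with all other entries zero. We claim that it satisfies the integral form of (4.3) up to $o(1)$ in $\ell^1$.

Restricting all inputs to $|n_i|\le R$ costs an error that tends to zero as $R\to\infty$, uniformly in $L$. Finitely many monomials remain. For large $L$, those with $\Omega=0$ are exactly the ones in (4.2). The others have $|\Omega|\ge1$, so their integrals are $O(\eta^{2d-2})$ by integration by parts. This proves the claim.

By Gronwall's inequality, $B$ exists on $[0,\tau_1]$ and $\|B-B^{\rm app}\|_{\ell^1}\to0$ uniformly there. In particular, $\sup|u|=O(\eta)$, so $u$ stays smooth.

Finally, $\|u(0)\|_{H^s}\to\delta/2$. At $T=\tau_1\eta^{2-2d}$, Fatou's lemma applied to the modes $1+Ln$ gives
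$$\liminf_{L\to\infty}\|u(T)\|_{H^s}\ge\frac{\delta S(\tau_1)}{2S(0)}\ge2K .\qquad∎$$

## 5. Proof of Theorem 2

The quintic equation is locally well posed in $H^s(\mathbb T)$ for $s>0$, with continuous dependence on the data, and smooth solutions are global [1].

Part (b) follows from (a) by Baire's theorem, as in [15]. For $K\in\mathbb N$, consider the data whose solution exists on $[0,K]$ and has norm greater than $K$ at some positive time. This set is open, and it is dense by (a). The intersection of these sets has the required property.

To prove (a), fix a trigonometric polynomial $v_0$ and $\delta,K>0$. We construct a growing solution whose datum is within $\delta$ of $v_0$. We will not compare its low-frequency part with the solution issued from $v_0$, which may be unstable. We control only the energy of that part.

### 5.1 Setup

Take $g$ and $\tau_*$ from Theorem 3, with growth factor $8K/\delta$. Constants may depend on $v_0,g,\tau_*,s,\delta$, but not on the large integer $N$. Put
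$$\beta=N^{-3/5},\qquad L=N^3\alpha,\qquad k_n=\alpha+Ln,\qquad J=\alpha^{1/10},\qquad\sigma=2+1/s .$$
Here $\alpha$ is the largest integer such that
$$\beta N^{1/2}(LN)^s\,\||D|^sg(0)\|\le\delta/2 .$$
Then
$$\alpha\asymp N^{1/(10s)-4}\ge N^{396},\qquad T:=\tau_*/(\beta^4Z_N)\lesssim N^{2/5}.$$

Let $u$ be the solution with the smooth datum $v_0+\sum\beta\hat g(0,n/N)e^{ik_nx}$. The $H^s$ norm of the perturbation tends to $\delta/2$.

Write $[F]$ for the mean of $F$ over $\mathbb T$. After multiplying $u$ by a time-dependent phase, we have
$$iu_t+u_{xx}=M(u):=\big(|u|^4-3[|u|^4]\big)u .$$
In Fourier variables, a quintic monomial of $M$ has coefficient
$$1-\#\{\text{unconjugated inputs whose frequency equals the output}\}.\tag{5.1}$$

Let $P_{\le J}$ be the projection onto the frequencies $|k|\le J$, and let $P_{>J}=1-P_{\le J}$. Define $v$ and $w=\sum a_n(t)e^{i(k_nx-k_n^2t)}$ by
$$\begin{aligned}
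iv_t+v_{xx}&=M_0+P_{\le J}\big(M(u)-M(v+w)\big),& v(0)&=v_0,\\
i\partial_ta&=R_3(a)-6[|v|^2]\,|a|^2a-3H_2(a)a,& a_n(0)&=\beta\hat g(0,n/N),
\end{aligned}\tag{5.2}$$
where
$$M_0=\big(|v|^4+6H_1|v|^2-3[|v|^4]-12H_1[|v|^2]\big)v .$$
Given $u$, this system is locally well posed for $v\in H^1$ and $\|a\|_N<\infty$, and $v$ is smooth. The quantity $H_1=H_1(a)\asymp N^{-1/5}$ is conserved.

Write $u=v+w+\rho+h$, where $\rho(0)=h(0)=0$ and
$$i\rho_t+\rho_{xx}=M(v+w)-M_0-(iw_t+w_{xx}),\tag{5.3}$$
$$ih_t+h_{xx}=P_{>J}\big(M(u)-M(v+w)\big).\tag{5.4}$$
Note that $h$ has only frequencies $|k|>J$.

Let $\|\cdot\|_1$ be the $\ell^1$ norm of the Fourier coefficients, and put
$$\mathsf E(v)=\big[\,|v|^2+|v_x|^2+\tfrac13|v|^6+3H_1|v|^4\,\big].$$
We work on an interval $[0,T']\subset[0,T]$ on which
$$\mathsf E(v)\le\mathsf E(v_0)+1,\qquad\|\rho\|_1+\|h\|_1\le\alpha^{-1/9},\tag{5.5}$$
and we improve both bounds.

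On this interval $\|v\|_{H^1}\lesssim1$. Proposition 9 therefore applies and gives
$$|a_n|\lesssim\beta\langle n/N\rangle^{-\sigma},\qquad\|w\|_1\lesssim N^{2/5},\qquad\sum_{|n|>N^2}|a_n|\lesssim\alpha^{-1}.$$
Also $\|P_{>R}v\|_1\lesssim R^{-1/2}$. The time derivatives of the profiles of $v$ and $w$ are $O(N^2)$ in $\ell^1$.

### 5.2 The energy of $v$

Without the projected term, the equation for $v$ conserves $\mathsf E$. Hence
$$\Big|\frac{d}{dt}\mathsf E(v)\Big|\lesssim\big\|P_{\le J}(M(u)-M(v+w))\big\|_{H^1}\lesssim JN^{8/5}\alpha^{-1/9}.$$
The total change of $\mathsf E(v)$ is $O(N^2\alpha^{-1/90})=o(1)$.

### 5.3 The error $\rho$

The right side of (5.3) is a quintic expression in $v$ and $a$. Truncate $v$ to the frequencies $|k|\le\alpha^{1/4}$, and $a$ to $|n|\le N^2$. After integration in time, this costs $O(N^2\alpha^{-1/8})$.

For a truncated monomial of $M(v+w)$, define $j,P,E$ from its factors $w$ as in (4.1). Let $\mu$ be the signed sum of its $v$-frequencies. Then
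$$\Omega=\alpha^2\big(j(j-1)+2(j-1)PN^3+(P^2-E)N^6\big)+2\mu(j\alpha+LP)+O(\alpha^{1/2}).$$
Since $|P|\le5N^2$ and $|\mu|\le5\alpha^{1/4}$, we have $|\Omega|\ge\alpha$ except in two cases.

- **$j=P=E=0$.** These monomials add up to
$$\big(|v|^4+6H_1|v|^2+3H_2\big)v-3\big([|v|^4]+4H_1[|v|^2]+H_2\big)v=M_0 .$$
- **$j=1$, $E=P^2$ and $\mu=0$.** The profile of their sum is
$$3[|v|^4]a+6[|v|^2]R_2(a)+R_3(a)-3\big([|v|^4]+4H_1[|v|^2]+H_2\big)a .$$
This is the right side of the second equation in (5.2).

Both families cancel in (5.3). Integration by parts in time bounds the contribution of all other monomials by $O(N^4\alpha^{-1})$. Thus
$$\|\rho\|_1\lesssim N^2\alpha^{-1/8}.\tag{5.6}$$

### 5.4 The error $h$

The main point is that the nearly resonant terms linear in $h$ act at a rate $O(1/T)$.

**Lemma 10.** *Consider the monomials of $M$ with one factor $h$ and four factors from $w$ and $P_{\le J^{1/4}}v$, such that $|\Omega|\le J^{1/2}$. The sum of their absolute values is $O(\beta^4Z_N\|h\|_1)$.*

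*Proof.* We use two facts about lattice points in a two-dimensional box.

First, a strictly convex arc contains $O(N^{2/3})$ of them (Jarník [19]).

Second, a hyperbola $(X-x_0)(Y-y_0)=c\ne0$ contains $N^{o(1)}$ of them, uniformly in the real parameters. To see this, translate the box to the origin. If there are three points, they are not collinear. Cramer's rule then gives $x_0,y_0\in\Delta^{-1}\mathbb Z$ for a positive integer $\Delta$, with $\Delta,|x_0|,|y_0|\le N^{O(1)}$. Multiply the equation by $\Delta^2$ and use the divisor bound.

Now fix the positions of the factors, the frequency $k$ of $h$, and the frequencies of $v$. Let $\iota_0=\pm1$ be the sign of the factor $h$. Let $\mu=O(J^{1/4})$ be the signed sum of the $v$-frequencies. Put $m=\iota_0k+\mu$, which is nonzero since $|k|>J$.

Let the $q$ factors $w$ have frequencies $p_i=\alpha+Ln_i$ and signs $\iota_i$. The residue of $\Omega$ modulo $L$ does not depend on the $n_i$. So at most one value of $\Omega$ occurs, and the $p_i$ satisfy a single equation
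$$\Big(m+\sum\iota_ip_i\Big)^2-\sum\iota_ip_i^2=B,\qquad B=\iota_0k^2+O(J^{1/2}).\tag{5.7}$$
Because $|k|>J$,
$$B=\pm m^2\quad\text{forces}\quad\iota_0=\pm1\ \text{ and }\ \mu=0 .\tag{5.8}$$

Let $C_q$ be the largest number of solutions $(n_i)$ in a box for which the coefficient (5.1) is nonzero. We have $\|v\|_1\lesssim1$, and the weights of $a$ are summable over boxes. It therefore suffices to prove
$$\beta^qC_q\lesssim\beta^4Z_N\asymp N^{-2/5}\log N .$$

**$q=0$.** By (5.8), $h$ is unconjugated and the output is $k$. The other inputs have smaller frequencies, so (5.1) vanishes. Thus $C_0=0$.

**$q=1$.** Equation (5.7) is nonconstant and of degree at most two. Thus $\beta C_1\lesssim N^{-3/5}$.

**$q=2$.** For the signs $(-,-)$, the solutions lie on an ellipse. For $(+,+)$ and $(+,-)$, the equation reads respectively
$$2(p_1+m)(p_2+m)=B+m^2,\qquad 2(m-p_2)(p_1-p_2)=B-m^2 .$$
If the right side is nonzero, this is a nondegenerate hyperbola.

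If the right side is zero, (5.8) shows that exactly one of the three frequencies $k,p_1,p_2$ is conjugated. The equation then says that it equals one of the other two, and the remaining one equals the output. The $v$-frequencies are too small to equal the output. So (5.1) vanishes unless $p_1=p_2=k$.

In all cases, $\beta^2C_2\lesssim\beta^2N^{2/3}=N^{-8/15}$.

**$q=3$.** Up to an additive constant, half the left side of (5.7) is given by the following table.

| signs | $X$ | $Y$ | expression |
|---|---|---|---|
| $(+,+,-)$ | $p_1-p_3$ | $p_2-p_3$ | $XY+m(X+Y+p_3)$ |
| $(+,+,+)$ | $p_1+p_3$ | $p_2+p_3$ | $XY-p_3^2+m(X+Y-p_3)$ |
| $(+,-,-)$ | $p_2+p_3$ | $p_2-p_1$ | $XY+p_3^2-m(Y+p_3)$ |

After the corresponding unimodular change of the $n_i$, the equation takes the form $(X'-x_0)(Y'-y_0)=c(n_3)$. Since $m\ne0$, the polynomial $c$ is nonconstant, and its degree is at most two. Each of its zeros contributes $O(N)$ solutions. Every other $n_3$ contributes $N^{o(1)}$. Thus $\beta^3C_3\le N^{-4/5+o(1)}$.

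**$q=4$.** The quadratic part of (5.7) is $2L^2\,y\cdot z$, in the unimodular coordinates
$$\begin{aligned}
y&=(n_1-n_2,\ n_3-n_4),& z&=(n_3-n_4-n_2,\ -n_4)&&\text{for }(+,-,+,-),\\
y&=(n_1,\ n_3-n_4),& z&=(n_2,\ n_1+n_2-n_4)&&\text{for }(+,+,+,-).
\end{aligned}$$
Lemma 7 gives $C_4\lesssim N^2\log N$. ∎

Let $\mathsf h(t)=\sup_{[0,t]}\|h\|_1$. By (5.4), the time derivative of the profile of $h$ is $O(N^{8/5}(\|\rho\|_1+\|h\|_1))$ in $\ell^1$. Integrate (5.4) and expand its right side.

- The terms containing $\rho$ contribute $O(N^4\alpha^{-1/8})$, by (5.6).
- The terms at least quadratic in $h$ contribute $O(N^2\alpha^{-1/9}\mathsf h)$.
- In the terms linear in $h$, replacing $v$ by $P_{\le J^{1/4}}v$ costs $O(N^2J^{-1/8}\mathsf h)$.
- The remaining monomials with $|\Omega|>J^{1/2}$ contribute $O\big(N^4J^{-1/2}(\mathsf h+N^2\alpha^{-1/8})\big)$, by integration by parts.

Since $\alpha\gtrsim N^{396}$, each coefficient of $\mathsf h$ in this list is $o(1)$. Lemma 10 covers all other terms. Hence
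$$\mathsf h(t)\lesssim N^4\alpha^{-1/8}+\beta^4Z_N\int_0^t\mathsf h .$$
As $\beta^4Z_NT=\tau_*$, Gronwall's inequality gives $\mathsf h\lesssim N^4\alpha^{-1/8}=o(\alpha^{-1/9})$.

Both bounds in (5.5) have now been strictly improved. For large $N$, they therefore hold on all of $[0,T]$.

### 5.5 Conclusion

Choose $R$ so that the region $|\xi|\le R$ carries at least a quarter of $\||D|^sg(\tau_*)\|^2$. Let $P_*$ be the projection onto the frequencies $k_n$ with $|n|\le RN$. By Proposition 9 and the choice of $\alpha$,
$$\liminf_{N\to\infty}\|P_*w(T)\|_{H^s}\ge\frac\delta2\cdot\frac12\cdot\frac{8K}\delta=2K .$$
These frequencies satisfy $\alpha\le|k_n|\lesssim LN$, and $(LN)^s\asymp N^{1/10}$. Hence (5.5) gives
$$\|P_*(v+\rho+h)(T)\|_{H^s}\lesssim N^{1/10}\alpha^{-1/9}\to0 .$$
Thus $\|u(T)\|_{H^s}>K$ for large $N$, while $\|u(0)-v_0\|_{H^s}<\delta$. This proves Theorem 2. ∎
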